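\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{qn}[theorem]{Question}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Confdim}{Confdim}
\newcommand{\R}{\mathbb R}
\newcommand{\AAA}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title{Logarithmic separation and strong accessibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which hyperbolic groups have logarithmic, or polylogarithmic, separation profile, and show that the profile of every other hyperbolic group is at least $\exp(c\sqrt{\log n})$. Along the way we prove Swarup's strong accessibility conjecture for all hyperbolic groups, with no hypothesis on $2$-torsion.
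\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group. Its \emph{separation profile} $\sep_G(n)$ is the least $s$ such that every subgraph $F$ of the Cayley graph with $|F|\le n$ vertices can be cut into components of size at most $|F|/2$ by deleting at most $s$ vertices. Write $f\lesssim g$ if $f(n)\le Cg(Cn)$ for some $C$ and all large $n$, and write $\simeq$ for the resulting equivalence. Benjamini, Schramm and Tim\'ar \cite{BST} introduced the profile and showed that it is monotone under coarse embeddings. They also showed that it is bounded for virtually free groups, and at least $\log n$ for all other hyperbolic groups. The following theorem of Lazarovich and Le~Coz concerns the case of equality.

\begin{theorem}[\cite{LL}]
A one-ended hyperbolic group $G$ with $\sep_G(n)\lesssim\log n$ is virtually a surface group, or splits over a two-ended subgroup.
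\end{theorem}

They also found an amalgam of two surface groups over $\mathbb Z$ whose profile is not logarithmic. This left open which hyperbolic groups do have logarithmic profile. We settle this problem.

Surface groups will always be closed and hyperbolic. An \emph{elementary} group is a finite or two-ended group. The \emph{one-ended factors} of a hyperbolic group are the one-ended vertex stabilizers of its Stallings--Dunwoody decomposition.

\begin{defn}\label{def-depth}
Let $H$ be a one-ended hyperbolic group that is not virtually a surface group. Delete from its JSJ decomposition the hanging Fuchsian vertices and the edges incident to them. A \emph{successor} of $H$ is a one-ended factor of the fundamental group of one of the remaining components. Virtual surface groups have no successors.

The \emph{depth} of a hyperbolic group $G$ is the supremum of the lengths $k\ge0$ of chains $H_1\ge\dots\ge H_k$ in which $H_1$ is a one-ended factor of $G$ and each $H_{j+1}$ is a successor of $H_j$.
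\end{defn}

If there is no hanging Fuchsian vertex to delete, then $H$ is its own successor, and its depth is infinite.

\begin{theoremA}\label{thmA}
Let $G$ be a hyperbolic group of depth $k$.
\begin{enumerate}
\item If $k<\infty$, then $(\log n/\log\log n)^k\lesssim\sep_G(n)\lesssim(\log n)^k$.
\item If $k=\infty$, then $\sep_G(n)\gtrsim\exp(c\sqrt{\log n})$ for some $c>0$.
\item $\sep_G(n)\simeq\log n$ if and only if $k=1$.
\end{enumerate}
\end{theoremA}

Thus a one-ended hyperbolic group has logarithmic profile exactly when it is virtually a surface group, or only virtually free groups remain after its hanging Fuchsian vertices are deleted. It also follows that depth is monotone under coarse embeddings.

For part (2) we need a descending chain of vertex groups to stabilize. Swarup conjectured that alternately splitting a hyperbolic group over finite and over two-ended subgroups is a finite process. Louder and Touikan \cite{LT} proved this for groups that are virtually without $2$-torsion. We prove it in general. A \emph{descendant} of $G$ is a subgroup obtained from $G$ by passing finitely many times to a vertex stabilizer of a finite graph of groups decomposition with elementary edge groups.

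\begin{theoremA}\label{thmB}
The one-ended descendants of a hyperbolic group $G$ fall into finitely many conjugacy classes, and strictly descending chains of them have bounded length. In particular, alternately taking Stallings--Dunwoody decompositions and non-trivial splittings over two-ended subgroups terminates after a number of steps bounded in terms of $G$.
\end{theoremA}

We write $\Confdim$ for Ahlfors regular conformal dimension. Carrasco and Mackay \cite{CM} proved the equivalence of (2) and (3) below in the absence of $2$-torsion.

\begin{cor}\label{corC}
For a non-elementary hyperbolic group $G$ the following are equivalent.
\begin{enumerate}
\item $\sep_G(n)\lesssim n^\epsilon$ for every $\epsilon>0$.
\item $G$ has a finite hierarchy of splittings over elementary subgroups that ends in finite groups and virtual surface groups.
\item $\Confdim\partial G\le1$.
\end{enumerate}
\end{cor}

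\subsection{About the proofs}
The lower bounds in Theorem~\ref{thmA} come from an idea of Lazarovich, Margolis and Mj \cite[Section~4]{LMM}. In a boundary without local cut points, a minimal separator meets every annulus of a fixed ratio around each of its points, since otherwise a path could detour through that annulus. Iterating gives a binary tree of points in the separator. They play this exponential growth against an upper bound coming from bounded valence.

Our boundaries do have cut pairs. However, for a separator that cuts the boundary of a successor, the detour can fail only at scales where the geodesic towards the center of the annulus follows the axis of a JSJ edge group. A long run of such scales is cheap to describe: it is determined by an axis and an integer. We therefore test the profile on balls for a generating set that contains long elements of the edge groups. A separator must branch many times before it leaves such a ball. Minimality does not pass to the boundaries of subgroups, so we replace it by a recursive majority vote.

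The upper bound uses functions with small $\ell^p$ energy for $p$ close to $1$, as in \cite{HMT}. Extending such a function across the hanging Fuchsian vertices costs a factor $1/(p-1)$.

Theorem~\ref{thmB} is proved by a different method. Following Dunwoody \cite{Dun} and Delzant--Potyagailo \cite{DP}, we cut a simply connected complex along tracks. They count triangles, and this count can increase when a vertex stabilizer acts dihedrally on the next tree. We use polygons whose corners cannot be cut off by tracks, and give an $n$-gon the weight $n-4$. This imitates boundary patterns in Haken manifolds \cite{Joh}. The total weight never increases, and a variant of an argument of Delzant \cite{Del} turns this bound into finiteness.

\subsection{Examples of separation profiles}
\begin{enumerate}
\item Glue three one-holed tori along their boundaries. The fundamental group has depth $1$.
\item Glue a one-holed torus to a closed hyperbolic surface along a primitive filling curve. The only successor is the surface group, so the depth is $2$ and the profile is $(\log n)^{2+o(1)}$.
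\item Double a surface group along a primitive filling curve, as in \cite{LL}. Alternatively, double a non-abelian free group along a maximal cyclic subgroup relative to which it has no free or cyclic splitting. In both cases there is no hanging Fuchsian vertex. The profile is at least $\exp(c\sqrt{\log n})$ and is smaller than every power of $n$.
\end{enumerate}
Theorem~\ref{thmA} does not determine the profile up to $\simeq$ when $k\ge2$.

\begin{qn}
For the doubles of free groups in (3), is $\log\sep_G(n)=O(\sqrt{\log n})$?
\end{qn}

\subsection{Earlier work}
Let $G$ be a one-ended hyperbolic group whose boundary has no local cut points. Mackay \cite{Mac} proved that $\Confdim\partial G>1$. Bensaid, Genevois and Tessera \cite{BGT} recently proved a power lower bound on $\sep_G$, and we recover this in Proposition~\ref{prop-lower}. Our concern is the groups of conformal dimension one, to which these results do not apply.

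Strong accessibility was first studied in \cite{DP}; see \cite{LT} for the history. The hypothesis on torsion in \cite{LT} holds for residually finite hyperbolic groups, but hyperbolic groups that are not residually finite have now been announced \cite{OAI,LM}.

\section{Preliminaries on Separation and JSJ}

Throughout, $G$ is a non-elementary hyperbolic group with a fixed Cayley graph, word metric $d$ and word length $|\cdot|$. (Theorems~\ref{thmA} and~\ref{thmB} are trivial for elementary groups.) Finite subgroups of $G$ have bounded order, and elementary subgroups have cyclic subgroups of bounded index.

\subsection{Cuts}
Dvo\v{r}\'ak and Norin \cite{DN} proved that a finite subgraph $F$ has treewidth at most $15\sep_G(|F|)$. Combined with the separator property of treewidth \cite{RoS}, this gives the following.

\begin{lemma}\label{lem-tw}
Let $F$ be a finite subgraph of the Cayley graph with some vertices marked, and let $s>15\sep_G(|F|)$ be an integer. There is a set $Z$ of at most $s$ vertices such that no component of $F-Z$ contains more than half of the marked vertices.
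\end{lemma}

\subsection{Boundaries}
Let $(\cdot|\cdot)$ be the Gromov product at $1$, and let $\rho(x,y)\asymp a^{-(x|y)}$ be a visual metric on $\partial G$. For each $x\in\partial G$ fix a geodesic ray $\gamma_x$ from $1$ to $x$. Tree approximation gives
\begin{equation}\label{eq-gp}
(\gamma_x(t)|y)=\min\{t,(x|y)\}+O(1).
\end{equation}
It also shows that if $g\gamma_z(t)$ is within a bounded distance of $1$ and $r=a^{-t}$, then
\begin{equation}\label{eq-zoom}
\rho(gx,gy)\asymp\frac{r\,\rho(x,y)}{\max\{r,\rho(x,z)\}\max\{r,\rho(y,z)\}}.
\end{equation}
We identify the boundary of a quasiconvex subgroup with its limit set.

\begin{theorem}[\cite{BM,Swa,BoK}]\label{thm-llc}
Let $H\le G$ be one-ended and quasiconvex. Then $\partial H$ is a locally connected continuum without cut points. Moreover, there is $A\ge1$ such that any $x,y\in\partial H$ are joined by a path in $\partial H$ of diameter at most $A\rho(x,y)$.
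\end{theorem}

\subsection{Splittings}\label{sec-split}
Let a hyperbolic group $H$ act cocompactly on a tree with elementary edge stabilizers. We use the following standard facts; see \cite[Section~1]{Bow}.
\begin{itemize}
\item Vertex stabilizers are quasiconvex. Hence all descendants of $G$ are quasiconvex.
\item The two sides of an edge $e$ have limit sets that cover $\partial H$ and meet in $\partial H_e$.
\item The visual diameters of the branches at a given vertex tend to zero.
\item Each point of $\partial H$ lies in the limit set of a vertex stabilizer, or is the unique point associated with an end of the tree.
\end{itemize}

A vertex is \emph{hanging Fuchsian} if its stabilizer $Q$ acts properly on $\mathbb H^2$ with a Cantor limit set, the action on the convex hull of the limit set is cocompact, and the incident edges correspond $Q$-equivariantly to the boundary geodesics of the hull.

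\begin{theorem}[Bowditch \cite{Bow}; see also \cite{PS}]\label{thm-jsj}
Let $H$ be a one-ended hyperbolic group that is not virtually a surface group. Its JSJ tree is cocompact, has two-ended edge stabilizers, and has no two adjacent hanging Fuchsian vertices. Every cut pair of $\partial H$ is the limit set of an edge stabilizer, or lies in the limit set of a hanging Fuchsian vertex stabilizer. If $H$ does not split over a two-ended subgroup, then $\partial H$ has no cut pair.
\end{theorem}

\begin{lemma}\label{lem-pairs}
Let $K$ be a successor of $H$. If a pair $\{z,w\}$ separates two points of $\partial K$ in $\partial H$, then it is the limit set of a JSJ edge stabilizer of $H$.
\end{lemma}

\begin{proof}
Otherwise $\{z,w\}\subset\partial Q$ for a hanging Fuchsian vertex stabilizer $Q$. The set $\partial K$ lies in the limit set $B$ of one branch at that vertex. Let $e$ be the first edge of this branch. Then $B-\partial H_e$ is a union of components of $\partial H-\partial H_e$. Each of them accumulates at both points of $\partial H_e$, because $\partial H$ has no cut point. The pair $\{z,w\}$ meets $B$ in at most one point, which lies in $\partial H_e$. So $B-\{z,w\}$ is connected, a contradiction.
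\end{proof}

\section{Bounded Complexity of Descendants}

\subsection{Scaffolds}

\begin{defn}
A \emph{scaffold} for $H\le G$ is a connected directed graph $\Gamma$ with a cocompact $H$-action, together with finitely many closed edge paths, called \emph{relators}, which need not respect the directions. We require the following.
\begin{enumerate}
\item Each vertex either is a sink and has elementary stabilizer, or has exactly two outgoing edges and finite stabilizer.
\item Some $H$-invariant \emph{height} function from the vertices to $\{0,1,2,\dots\}$ strictly decreases along directed edges.
\item Attaching discs along all translates of the relators gives a simply connected complex.
\end{enumerate}
The \emph{cost} of the scaffold is $\sum_i\max\{n_i-4,0\}$, where the $n_i$ are the lengths of the relators.
\end{defn}

The group $G$ has a scaffold: subdivide each edge of the Cayley graph, direct both halves away from the midpoint, and take the relators of a finite presentation.

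\begin{prop}\label{prop-descent}
Suppose that $H$ has a scaffold of cost at most $c$, and acts without inversions on a tree $T$ with elementary edge stabilizers. Then every vertex stabilizer $H_v$ has a scaffold of cost at most $c$.
\end{prop}

\begin{proof}
We assign a subtree $I_u\subset T$ to each vertex $u$ of $\Gamma$, and a vertex $p(e)\in T$ to each edge $e$. The assignment is equivariant and is made by induction on height.

Let $u$ be a sink. If $\Stab(u)$ is elliptic, let $I_u$ be a vertex that it fixes. Otherwise let $I_u$ be its invariant line, on which it acts properly and cocompactly.

Now let $u$ have outgoing edges $e_1,e_2$, ending at $u_1,u_2$. If $I_{u_1}$ and $I_{u_2}$ are disjoint, let $I_u$ be the shortest segment between them, with endpoints $p(e_i)\in I_{u_i}$. If they meet, the finite group $\Stab(u)$ fixes a vertex of their intersection, and we let $I_u$, $p(e_1)$ and $p(e_2)$ all be that vertex. In both cases
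\begin{equation}\label{eq-corner}
I_u\cap I_{u_i}=\{p(e_i)\}.
\end{equation}

Take disjoint copies of all the $I_u$. For each edge $e$ of $\Gamma$ from $u$ to $u'$, join the copies of $p(e)$ in $I_u$ and $I_{u'}$ by an edge, which we call a \emph{corner}. The resulting graph is $H$-cocompact and homotopy equivalent to $\Gamma$. It has an equivariant map $\pi$ to $T$ that collapses the corners. A relator of length $n$ lifts to a closed path in which $n$ corners alternate with $n$ \emph{sides}. Each side is a possibly degenerate segment in some $I_u$.

For each relator, attach a free $H$-orbit of discs along the translates of its lift. This gives a simply connected complex $X$. Extend $\pi$ equivariantly, so that in each disc the preimage of the edge midpoints of $T$ is a finite union of disjoint properly embedded arcs.

Let $N$ be the open ball of radius $1/2$ about $v$, and collapse each component of $X-\pi^{-1}(N)$ to a point. The quotient is simply connected, since the collapsed subcomplexes are connected. It is $H_v$-cocompact, since an element that takes one cell over $v$ to another fixes $v$. Let $\Gamma_v$ be its $1$-skeleton.

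The collapsed points are declared to be sinks of height $0$. The stabilizer in $H_v$ of such a point fixes an edge of $T$ at $v$, and so is elementary. The other vertices of $\Gamma_v$ are the copies of $v$ in the various $I_u$. We give such a copy the height of $u$ plus $1$. The edges of $\Gamma_v$ are the corners over $v$, which keep their directions, and the half-edges of the $I_u$ at $v$, which we direct towards the collapsed points.

If $u$ is a sink and $I_u=\{v\}$, the copy of $v$ is a sink with stabilizer $\Stab(u)$. In every other case the copy has finite stabilizer and exactly two outgoing edges. These are two half-edges if $v$ is interior to $I_u$, a half-edge and a corner if $v$ is an endpoint of a non-degenerate $I_u$, and two corners if $I_u=\{v\}$. So $\Gamma_v$ is a scaffold for $H_v$.

Its relators come from the regions into which the arcs cut the discs. Each $H$-orbit of regions is used at most once. A region with $j$ corners and $m$ arcs gives a relator of length $j+2m$. A disc with $n$ corners and $M\ge1$ arcs has $M+1$ regions, of total length $n+4M$. Hence the sum of $j+2m-4$ over its regions is $n-4$.

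It remains to check that no term of this sum is negative. This is clear if $m\ge2$. If $m=1$, the two ends of the arc map to the same midpoint of $T$. They cannot lie on one side, because sides embed in $T$. They cannot lie on consecutive sides, by \eqref{eq-corner}. So $j\ge2$.
\end{proof}

\subsection{Removing short relators}
The cost does not see relators of length at most $4$, and the construction above creates many of them.

\begin{prop}\label{prop-reduce}
If $H$ has a scaffold of cost at most $c$, then it has one whose relators have total length at most $5c$.
\end{prop}

\begin{proof}
Among scaffolds of cost at most $c$, choose one that minimizes $\mu=\sum(1+1/|\Stab(u)|)$, where the sum is over orbits of vertices. The minimum exists because finite subgroups have bounded order. We show that $\Gamma$ has no embedded cycle of length at most $4$. This suffices: after cyclically reducing the relators and discarding the trivial ones, each has length $n\ge5$, and so $n\le5(n-4)$.

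We use equivariant quotients of $\Gamma$ that fold or collapse edges. In each of them, any two identified vertices are joined by a path with null-homotopic image. Such a quotient is surjective on $\pi_1$. So the images of the relators again satisfy condition (3), and the cost does not increase.

The basic move is the following. Let $u$ have outgoing edges ending at $u_1,u_2$. Let $t$ be a vertex that is lower than $u$ and fixed by $\Stab(u)$, and suppose that each $u_i$ equals $t$ or is joined to $t$ by a unique edge. To \emph{push $u$ to $t$}, send $u$ to $t$, send its outgoing edges onto those edges (or to $t$), and redirect its incoming edges to $t$. Doing this equivariantly gives a scaffold with smaller $\mu$. So no push is possible.

\emph{There are no double edges.} Otherwise push the higher endpoint to the lower one.

\emph{No two vertices have the same pair $\{u_1,u_2\}$ of out-neighbors.} Suppose that $u$ and another vertex do, and let $P$ be the stabilizer of the pair.

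If $P$ is finite, identify all vertices with these out-neighbors, and fold their outgoing edges. Give the new vertex the least of their heights, and do the same for all translates. The new vertex has stabilizer $P$. Either an orbit has disappeared or a finite stabilizer has grown, so $\mu$ decreases.

If $P$ is infinite, then $u_1,u_2$ are sinks whose stabilizers have the same limit set. Collapse each component of the union of the translates of the edges $uu_1$ and $uu_2$. Each component becomes a sink. Its stabilizer preserves a pair of points of $\partial G$, and so is elementary. Again $\mu$ decreases.

\emph{There are no triangles.} In a triangle we have $u\to u_1\to u_2$ and $u\to u_2$. The heights of $u_1$ and $u_2$ differ, so $\Stab(u)$ fixes both. Push $u$ to $u_1$.

\emph{There are no squares.} Let $u,u_1,t,u_2$ be a square in which $u$ is highest. We have already excluded $u_1\leftarrow t\to u_2$. Suppose that $u_1\to t\leftarrow u_2$. Then $t$ is the only common out-neighbor of $u_1$ and $u_2$. So $\Stab(u)$ fixes $t$, and we can push $u$ to $t$. Up to symmetry, the remaining case is $u_1\to t\to u_2$. Here $\Stab(u)$ fixes $u_1$ and $u_2$. If it moved $t$ to $t'\ne t$, then $u_1,t,u_2,t'$ would be a square of the kind just excluded. So again we can push $u$ to $t$.
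\end{proof}

\subsection{Finiteness}
Let $\KK$ be the $1$-skeleton of the barycentric subdivision of a Rips complex of $G$, with parameter as in \cite[Section~9]{DG}. It is a connected graph on which $G$ acts properly and cocompactly. Let $V$ be the group of all lifts of elements of $G$ to the universal cover of $\KK$, so that the kernel of $V\to G$ is $\pi_1\KK$. The next theorem is the form of the Rips--Sela canonical representatives \cite{RiS} that allows torsion. It is stated in \cite{DG} for relations of length three, and the general case follows by triangulating.

\begin{theorem}[Dahmani--Guirardel {\cite[Section~9]{DG}}]\label{thm-lift}
For each finite presentation of a group $L$ there is $\kappa$ with the following property. Given any homomorphism $L\to G$, the images of the generators can be lifted to $V$ so that each defining relator becomes a product of at most $\kappa$ elements of $\pi_1\KK$, each freely homotopic to a loop of length at most $\kappa$.
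\end{theorem}

\begin{prop}\label{prop-finite}
For each $c$, only finitely many conjugacy classes of finitely generated one-ended subgroups $H\le G$ have a scaffold of cost at most $c$.
\end{prop}

\begin{proof}
In this proof, bounded means bounded in terms of $G$ and $c$. Take a scaffold as in Proposition~\ref{prop-reduce}. Its edge stabilizers are finite. The edges that lie on no translate of a relator separate the associated $2$-complex, so they are dual to a tree. Since $H$ is one-ended, it fixes a vertex of this tree. Passing to the corresponding subcomplex, we get a simply connected $H$-complex with at most $5c$ orbits of edges.

Thus $H$ is the quotient of the fundamental group of a bounded graph of groups by relators of bounded total syllable length. The vertex groups $H_u$ are elementary and the edge groups are finite. For each $u$, choose a generating set $S_u$ of $H_u$ of bounded size, which contains the incident edge groups and the syllables that lie in $H_u$. Then $H$ is generated by the stable letters and the $S_u$, subject to
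\begin{enumerate}
\item[(a)] a bounded number of relations of bounded length, and
\item[(b)] for each $u$, all relations that hold among the elements of $S_u$.
\end{enumerate}

We now weaken (b). If $H_u$ is finite, keep a finite presentation of it on $S_u$. If $H_u$ is infinite, take a cyclic subgroup of bounded index, and keep only finitely many relations saying that its preimage in the free group on $S_u$ becomes abelian. Let $L$ be the group defined by these relations and (a). It maps onto $H$, and its presentation can be chosen from a finite list that depends only on $G$ and $c$.

Apply Theorem~\ref{thm-lift} to $L\to H\le G$. Let $Y\subset\KK$ be the union of the $H$-translates of the short loops that it provides. Then $Y/H$ has a bounded number of edges. Collapse each component of $Y$ to get a graph $\KK'$. Let $V'$ be the group of lifts of elements of $H$ to the universal cover $T'$ of $\KK'$. It acts on the tree $T'$ with finite edge stabilizers. The short loops die in $\KK'$, so $L\to H$ lifts to a homomorphism $L\to V'$.

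We claim that the relations (b) hold in $V'$. This is clear if $H_u$ is finite. Otherwise $S_u$ generates a virtually abelian group $E\le V'$. The kernel of $E\to H_u$ acts freely on $T'$, so it is trivial or infinite cyclic. In the second case $E$ preserves the axis of the kernel and acts properly on it. The kernel then has finite index in $E$, which is impossible because $H_u$ is infinite. This proves the claim.

So $V'\to H$ has a section, through which $H$ acts on $T'$ with finite edge stabilizers. Being one-ended, $H$ fixes a vertex of $T'$, and hence a vertex of $\KK'$. As $H$ is infinite, this vertex is a component of $Y$. The quotient of that component by $H$ has bounded size, so $H$ is generated by elements that move some vertex of $\KK$ a bounded distance. There are finitely many such subgroups up to conjugacy.
\end{proof}

\section{Functions of Small Energy}

Let $X$ be a connected graph on which a hyperbolic group acts properly and cocompactly. For a real function $u$ on the vertices and $0<\theta\le1$, put
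\[
E_\theta(u)=\sum_{\text{edges }xy}|u(x)-u(y)|^{1+\theta}.
\]
Let $\AAA_k(X)$ consist of the functions that extend continuously to $\partial X$ and satisfy $E_\theta(u)=O(\theta^{-k})$. This is an algebra that contains the constant and the finitely supported functions, and it is closed under composition with Lipschitz maps $\R\to\R$. We say that the group has \emph{property $P_k$} if $\AAA_k(X)$ separates the points of $\partial X$. This does not depend on the choice of $X$.

\begin{lemma}[cf.\ \cite{HMT}]\label{lem-energy}
Let $\AAA$ be a unital algebra of continuous functions on $G\cup\partial G$ that separates points and is closed under composition with Lipschitz maps. There are $u_1,\dots,u_q\in\AAA$ and a constant $C$ such that, for all $n$ and $\theta$,
\[
\sep_G(n)\le Cn^\theta\bigl(1+\max_iE_\theta(u_i)\bigr).
\]
In particular, $P_k$ implies that $\sep_G(n)\lesssim(\log n)^k$.
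\end{lemma}

\begin{proof}
Let $F$ be a subgraph with $n$ vertices. Translate it so that $o\mapsto\sum_{x\in F}d(o,x)$ is minimal at $o=1$. Fix a large $t$, and let $U_\xi=\{x:(x|\xi)>t\}$ for $\xi\in\partial G$. Moving $o$ to $\gamma_\xi(t)$ brings it closer by $t-O(1)$ to each vertex of $U_\xi$. So no $U_\xi$ contains more than two thirds of $F$.

Fix a finite family of open subsets of $G\cup\partial G$ that covers $\partial G$. Choose them so small that each one, together with all those whose closures meet its closure, lies in some $U_\xi$. They cover all but finitely many vertices. Hence, if $n$ is large, two of them have disjoint closures and contain at least $cn$ vertices of $F$ each, where $c>0$ is a constant.

For each pair with disjoint closures, the Stone--Weierstrass theorem and truncation give a function $u_i\in\AAA$ that is $0$ on one set and $1$ on the other. Let $u$ be the function for our pair. Averaging over $\tau\in(0,1)$, we find a set $\{u>\tau\}$ whose edge boundary in $F$ has size at most
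\[
\sum_{xy\subset F}|u(x)-u(y)|\le\sum_{xy\subset F}\Bigl(\frac1n+n^\theta|u(x)-u(y)|^{1+\theta}\Bigr)\le C+n^\theta E_\theta(u).
\]
Deleting one endpoint of each boundary edge leaves components of size at most $(1-c)n$. Repeating this a bounded number of times on the largest component proves the inequality. For the last assertion take $\theta=1/\log n$.
\end{proof}

The next proof uses functions that are constant along boundary geodesics; compare the constructions of \cite{BrK}.

\begin{prop}\label{prop-upper}
A hyperbolic group of depth at most $k<\infty$ has property $P_k$.
\end{prop}

\begin{proof}
Given a splitting with Bass--Serre tree $T$, we take $X$ to be a tree of connected graphs $X_v$, indexed by the vertices of $T$. We arrange that the action on the vertices of $X$ is free, and that each vertex of $X_v$ lies on at most one edge leaving $X_v$.

\emph{Finite edge groups.} Suppose that the edge groups are finite and the vertex groups have $P_k$. The indicator function of a branch lies in $\AAA_0(X)$. These functions separate any two boundary points that do not lie in a common $\partial X_v$. A function in $\AAA_k(X_v)$ extends to one in $\AAA_k(X)$: on each branch at $v$, give it the value that it takes at one of the vertices where the branch is attached. So the whole group has $P_k$.

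This settles $k=0$. By induction on $k$, it remains to treat a one-ended group $H$ of depth at most $k$, where $k\ge1$.

\emph{Surface groups.} The Euclidean coordinates on the disc model, restricted to an orbit, have energy $O(\sum_je^je^{-(1+\theta)j})=O(1/\theta)$. So virtual surface groups have $P_1$.

\emph{Hanging Fuchsian vertices.} In the remaining case $H$ has a hanging Fuchsian vertex, since its depth is finite. Collapse all edges of the JSJ tree that are not incident to such a vertex. The resulting tree $T$ is bipartite. Its other vertices, which we call \emph{ordinary}, have stabilizers of depth at most $k-1$, and these have $P_{k-1}$.

Let $e$ join an ordinary vertex $v$ to a hanging vertex $q$, and let $B_e\subset X$ be the branch at $v$ that contains $X_q$. We construct a function $t_e:B_e\to\R$. Map $X_q$ equivariantly to the convex hull in $\mathbb H^2$, sending the vertices where a branch is attached into the corresponding boundary geodesic. Let $\beta\cong\R$ be the geodesic that corresponds to $e$, and let $\sigma$ be the nearest point projection to $\beta$. Choose $g\in H_e$ that translates $\beta$ in the positive direction.

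There is a $g$-invariant measure $\nu$ on $\beta$, with support $\sigma(\partial X_q-\partial\beta)$ and mass $1$ per period, such that $\nu(I)\le C|I|^\eta$ for some $\eta>0$ and all intervals of length $|I|\le 1$. For instance, project the Patterson--Sullivan measure on one fundamental domain of $g$, and take its translates. On $X_q$, let $t_e$ be the composition of $\sigma$ with a distribution function of $\nu$. Every other boundary geodesic projects into a gap of the support, so $t_e$ extends by constants to the rest of $B_e$. It also extends continuously to $\partial B_e$, taking the values $\pm\infty$ exactly on $\partial H_e$.

The edges of $X_q$ at distance between $j$ and $j+1$ from $\beta$ project to intervals of length $O(e^{-j})$ with bounded overlap. Summing over the edges $xy$ of $B_e$ with $t_e(x)$ in a given unit interval, we get
\begin{equation}\label{eq-slab}
\sum|t_e(x)-t_e(y)|^{1+\theta}\le C\sum_{j\ge0}e^{-\eta\theta j}\le C'/\theta.
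\end{equation}

Choose a path $\alpha_e:\R\to X_v$ of constant speed with $g\alpha_e(t)=\alpha_e(t+1)$. If $x\in B_e$ is adjacent to $X_v$, then $\alpha_e(t_e(x))$ is within a bounded distance of $x$. We make all these choices for finitely many edges $e$ and translate them, so that the constants are uniform. We obtain two kinds of functions.

(i) Let $u\in\AAA_{k-1}(X_v)$, extended linearly over edges. Extend it to each branch $B_e$ at $v$ by $u\circ\alpha_e\circ t_e$. The extension is continuous up to $\partial X$, because the diameters of the branches tend to zero. Each edge of $X_v$ is traversed a bounded number of times by the paths $\alpha_e$. So \eqref{eq-slab} bounds the energy inside the branches by $CE_\theta(u)/\theta$. The edges that leave $X_v$ contribute at most $CE_\theta(u)$. Hence the extension lies in $\AAA_k(X)$.

(ii) Let $\phi:\R\to\R$ be Lipschitz with compact support. Then $\phi\circ t_e$, extended by zero outside $B_e$, lies in $\AAA_1(X)$.

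Distinct ordinary vertices have disjoint limit sets. Assign to $\xi\in\partial X$ the ordinary vertex whose limit set contains it, if there is one. Otherwise assign the unique hanging vertex or end of $T$ to which $\xi$ belongs. Now let $\xi\ne\xi'$.

If they are assigned the same ordinary vertex, a function of type (i) separates them. If they are assigned the same hanging vertex, then neither is an endpoint of a boundary geodesic. So $t_e(\xi)\ne t_e(\xi')$ for any edge $e$ at that vertex, and a function of type (ii) separates them. Otherwise some edge $e$ lies between the places assigned to them. Exactly one of the two points lies in $\partial B_e-\partial H_e$, and again a function of type (ii) separates them.
\end{proof}

\section{Growth of Separators}\label{sec-growth}

In this section, $H_1\ge\dots\ge H_k$ are one-ended quasiconvex subgroups of $G$, each a successor of the previous one. Write $\Lambda_j=\partial H_j$. The \emph{stationary case} is the case in which $k=2$ and $H_1=H_2$.

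\begin{prop}\label{prop-lower}
We have $\sep_G(n)\gtrsim(\log n/\log\log n)^k$, and $\sep_G(n)\gtrsim\log n$ if $k=1$. In the stationary case $\sep_G(n)\gtrsim\exp(c\sqrt{\log n})$ for some $c>0$. If in addition $\Lambda_1$ has no cut pair, then $\sep_G(n)\gtrsim n^c$ for some $c>0$.
\end{prop}

Constants in this section depend only on $G$ and the chain.

\subsection{Straight levels}
Let $A$ satisfy Theorem~\ref{thm-llc} for all the $\Lambda_j$. Fix an integer $\ell$ with $a^{-\ell}\le1/16$, and put
\[
r_n=a^{-n\ell},\qquad v(x,n)=\gamma_x(n\ell).
\]
We call $n$ a \emph{level}, and only use levels with $r_n\le\frac12\diam\Lambda_k$. If $\rho(x,y)=O(r_n)$ and $|n-n'|=O(1)$, then $d(v(x,n),v(y,n'))=O(1)$.

Consider the maximal two-ended subgroups of $G$ that contain a JSJ edge stabilizer of one of $H_1,\dots,H_{k-1}$. Let $\EE$ be a finite set of representatives of their conjugacy classes. A \emph{line} is a left coset of a member of $\EE$. Choose $D$ so that any geodesic with the same endpoints as a line lies in its $D$-neighborhood. Distinct lines have disjoint limit sets, and only finitely many meet a given ball. So there is $D_0$ such that the $D$-neighborhoods of distinct lines meet in a set of diameter at most $D_0$.

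Put $W=D_0+\ell$. A level $n$ is \emph{straight for $z\in\partial G$} if $n\ell\ge W$ and $\gamma_z([n\ell-W,n\ell+W])$ lies in the $D$-neighborhood of a line. Consecutive straight levels use the same line.

The following lemma takes the place of the absence of local cut points in \cite{LMM}. It is proved in Section~\ref{sec-detour}.

\begin{lemma}\label{lem-detour}
There is $N$ with the following property. Let $j\ge2$ and $x,y,z\in\Lambda_j$, and let $n$ be a level that is not straight for $z$. Suppose that $\rho(x,z)$ and $\rho(y,z)$ lie in $[r_n/8,8Ar_n]$. Then $x$ and $y$ are joined by a path in
\[
\{p\in\Lambda_{j-1}: r_n/N\le\rho(p,z)\le Nr_n\}.
\]
\end{lemma}

\subsection{Colorings and strands}
Let $s$ and $m$ be large integers. Let $R=C_0s$, where the constant $C_0$ is fixed after Claim~\ref{claim-strand}. Let $\Sigma$ consist of the generators of $G$, their inverses, and all elements of length at most $R$ in the members of $\EE$. Write $\|\cdot\|$ for word length with respect to $\Sigma$. Let $F_0$ and $F$ be the subgraphs of the original Cayley graph induced on $\{\|g\|\le m\}$ and $\{\|g\|\le2m\}$. Two-ended subgroups are undistorted, so
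\begin{equation}\label{eq-size}
\log|F|=O(m\log s),\qquad\text{and}\quad\log|F|=O(m)\ \text{ if }\EE=\emptyset.
\end{equation}

Let $Z\subset F$ have at most $s$ vertices. Let $\chi:G\to\{0,1\}$ be a coloring that is constant on each component of $F-Z$.

For each $x\in\Lambda_1$ and each level $n$, choose three \emph{children} of $x$ in the smallest $\Lambda_j$ that contains $x$, at distances $0$, $r_n/2$ and $r_n$ from $x$. They exist because $\Lambda_j$ is connected, and they are pairwise at least $r_n/2$ apart. Define
\[
\chi(x,n)=\begin{cases}\chi(v(x,n))&\text{if }v(x,n)\notin F_0,\\ \text{the majority of }\chi(x',n+1)\text{ over the children }x'&\text{if }v(x,n)\in F_0.\end{cases}
\]
The recursion stops because $F_0$ is finite.

Suppose that $v(x,n)\in F_0$. Repeatedly pass to a child of the same color, until the associated vertex leaves $F_0$, and join the successive vertices by geodesics. We call the result a \emph{descending path}. It lies in $F$, since $m$ is large, and it ends at a vertex of color $\chi(x,n)$.

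A \emph{$j$-switch at level $n$} is a pair $(x,y)$ of points of $\Lambda_j$ with $\rho(x,y)\le r_n$ and $\chi(x,n)\ne\chi(y,n)$. Its \emph{slack} is $m-\|v(x,n)\|$. Any path in $\Lambda_j$ whose ends have different colors at level $n$ contains a $j$-switch at that level.

Fix $C_1$ such that $v(x,n)$ and $v(y,n)$ both lie in $F_0$ whenever the slack is at least $C_1$. In that case, take a child of $x$ and a child of $y$ with the same colors as their parents. Join them in $\Lambda_j$ by a path of diameter at most $3Ar_n$. This path contains a $j$-switch at level $n+1$, within $4Ar_n$ of $x$.

Starting at level $n_0$ and repeating until the slack first drops below $C_1$, we get $j$-switches $(x_n,y_n)$ for $n_0\le n\le n_1$. We call this sequence a \emph{strand}, and $z=x_{n_1}$ its \emph{tip}. Then $\rho(x_n,z)\le5Ar_n$ for all $n$.

For $n<n_1$, at least two children of $x_n$ share its color. One of these is at distance at least $r_n/4$ from $z$, and we call it the \emph{outer child}. Define the outer child of $y_n$ in the same way. Passing to further children moves a point by at most $2r_{n+1}$ in total. So any point $p$ obtained in this way from an outer child satisfies
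\begin{equation}\label{eq-outer}
r_n/8\le\rho(p,z)\le8Ar_n.
\end{equation}

Put $\Cone(x,n)=\{g\in G:(g|x)\ge n\ell-C_2\}$. We take the constant $C_2$ so large that all descending paths from $v(x,n)$ lie in $\Cone(x,n)$, and so that the following holds.

\begin{claim}\label{claim-strand}
There is $c>0$ such that $|Z\cap\Cone(x_{n_0},n_0)|\ge c(n_1-n_0)$ for every strand.
\end{claim}

\begin{proof}
For $n_0\le n<n_1$, take descending paths from $v(x_n,n)$ and $v(y_n,n)$ through the outer children, and join their initial vertices by a geodesic. This gives a path in $F$ whose ends have different colors, so it meets $Z$. By \eqref{eq-gp} and \eqref{eq-outer}, every vertex $g$ on it satisfies $(g|z)=n\ell+O(1)$. So these paths lie in $\Cone(x_{n_0},n_0)$ if $C_2$ is large, and each vertex lies on a bounded number of them.
\end{proof}

The constant $c$ does not depend on $R$. Every strand has $n_1-n_0\le s/c$, so we can fix $C_0$ such that
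\begin{equation}\label{eq-R}
(n_1-n_0)\ell+2D\le R\quad\text{for every strand.}
\end{equation}

\subsection{Branching}
Let $f_j(b)$ be the infimum of $|Z\cap\Cone(x,n)|$ over all levels $n$ and all $j$-switches $(x,y)$ at level $n$ with slack at least $b$. Slack changes by a bounded amount at each step of a strand. So Claim~\ref{claim-strand} gives constants $c',C_3>0$ such that
\begin{equation}\label{eq-base}
f_j(b)\ge c'b\quad\text{for }b\ge C_3.
\end{equation}

\begin{claim}\label{claim-branch}
There is $C_4$ such that, for $j\ge2$,
\[
f_j(b)\ge\sum_{1\le i\le b/C_4}f_{j-1}(b-C_4i).
\]
\end{claim}

\begin{proof}
Take a strand that starts at a $j$-switch with slack at least $b$, and let $z$ be its tip. Suppose that all the levels in an interval $[n',n'']\subset[n_0,n_1]$ are straight for $z$. They use the same line, so \eqref{eq-R} gives
\[
\|v(z,n')^{-1}v(z,n'')\|\le2D+1.
\]
Let $q(n)$ be the number of levels in $(n_0,n]$ that are not straight for $z$. It follows that the slack of $(x_n,y_n)$ is at least $b-C(q(n)+1)$, for a constant $C$.

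We will choose large constants $N_1$, $N_2$ and $C_4$, in this order. Let $1\le i\le b/C_4$, and let $n$ be the $(iN_2)$-th level after $n_0$ that is not straight for $z$. If $C_4$ is large, the slack stays at least $b-C_4i/2\ge C_4/2$ until this level is reached. In particular the level exists, and $n<n_1$.

Start from the outer children of $x_n$ and $y_n$, and pass to children of the same color down to level $n+N_1$. The slack is large enough that all the associated vertices lie in $F_0$. We reach two points of $\Lambda_j$ that satisfy \eqref{eq-outer} and have different colors at level $n+N_1$. Join them by the path of Lemma~\ref{lem-detour}. This path contains a $(j-1)$-switch $(x',y')$ at level $n+N_1$, with
\[
r_n/N\le\rho(x',z)\le Nr_n.
\]
The distance from $v(x',n+N_1)$ to $v(x_n,n)$ is bounded in terms of $N$ and $N_1$. So the new switch has slack at least $b-C_4i$.

If $N_1$ is large, then $(g|x')$ is much larger than $(x'|z)$ for every $g\in\Cone(x',n+N_1)$. Hence $(g|z)=(x'|z)+O(1)=n\ell+O(1)$ for all such $g$. The chosen levels differ from $n_0$, and from each other, by at least $N_2$. So if $N_2$ is large, the cones of the new switches are pairwise disjoint and lie in $\Cone(x_{n_0},n_0)$. The claim follows.
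\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-lower}]
By \eqref{eq-base}, Claim~\ref{claim-branch} and induction on $j$, there is $c>0$ such that $f_k(b)\ge cb^k$ for all $b$ larger than a constant. In the stationary case $f_1=f_2$, so $f_2(b)\ge f_2(b-C_4)+f_2(b-2C_4)$ for $b\ge 2C_4$. Hence in that case $f_2(b)\ge e^{cb}$ for large $b$.

Put $m=\lceil Ms^{1/k}\rceil$, or $m=\lceil M\log s\rceil$ in the stationary case, where $M$ is a large constant. We claim that
\begin{equation}\label{eq-goal}
\sep_G(|F|)\ge s/15\quad\text{for all large }s.
\end{equation}

Suppose not. Since $\Lambda_k$ is connected, it contains $2s+1$ points that are pairwise at least $\diam(\Lambda_k)/4s$ apart. At some level $n_0=O(\log s)$ their cones are pairwise disjoint. If $M$ is large, then $n_0\ell\le m/2$. Mark the $2s+1$ corresponding vertices $v(x,n_0)\in F_0$, and let $Z$ be given by Lemma~\ref{lem-tw}.

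At least $s+1$ of the cones miss $Z$. Among these there are two, at points $x$ and $y$ say, whose marked vertices lie in different components of $F-Z$. Let $\chi$ be the indicator function of the component that contains $v(x,n_0)$. Descending paths in the two cones avoid $Z$, so $\chi(x,n_0)=1$ and $\chi(y,n_0)=0$. A path from $x$ to $y$ in $\Lambda_k$ therefore contains a $k$-switch at level $n_0$, and its slack is at least $m/2$. Hence $s\ge|Z|\ge f_k(m/2)$. This is false if $M$ is large, which proves \eqref{eq-goal}.

By \eqref{eq-size}, $\log|F|=O(s^{1/k}\log s)$ for the first choice of $m$, and $\log|F|=O((\log s)^2)$ for the second. If $k=1$, or if we are in the stationary case and there is no cut pair, then $\EE=\emptyset$. The bounds then improve to $O(s)$ and $O(\log s)$ respectively. Together with \eqref{eq-goal}, these give the four assertions.
\end{proof}

\section{Proof of Main Theorems}

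\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $c$ be the cost of a scaffold for $G$. By Proposition~\ref{prop-descent}, every descendant has a scaffold of cost at most $c$. By Proposition~\ref{prop-finite}, the one-ended descendants fall into finitely many conjugacy classes.

It remains to see that a strictly descending chain meets each class at most once. Suppose that $H$ is an infinite quasiconvex subgroup and $gHg^{-1}\le H$. By \cite{GMRS}, there is a bound on the number of distinct cosets $g_iH$ for which $\bigcap_ig_iHg_i^{-1}$ can be infinite. Taking $g_i=g^i$, we find that $g^j\in H$ for some $j\ge1$. Then $H=g^jHg^{-j}\le gHg^{-1}$, so $gHg^{-1}=H$.

The last assertion follows, because the vertex groups of a non-trivial splitting are proper subgroups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The upper bound in (1) follows from Proposition~\ref{prop-upper} and Lemma~\ref{lem-energy}. The groups in a chain as in Definition~\ref{def-depth} are descendants of $G$, and so are quasiconvex. Proposition~\ref{prop-lower} therefore gives the lower bound in (1).

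If the depth is infinite, there are arbitrarily long chains. By Theorem~\ref{thmB}, one of them has $H_j=H_{j+1}$ for some $j$. The stationary case of Proposition~\ref{prop-lower} then gives (2).

If $k=1$, then $\sep_G(n)\simeq\log n$ by (1) and Proposition~\ref{prop-lower}. If $k\ne1$, then by (1) and (2) the profile is either bounded or at least $(\log n/\log\log n)^2$. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
Assume (1). By Theorem~\ref{thmB}, $G$ has a finite hierarchy whose terminal groups are finite, or are one-ended and do not split over a two-ended subgroup. Suppose that an infinite terminal group $H$ is not virtually a surface group. By Theorem~\ref{thm-jsj}, $\partial H$ has no cut pair, and $H$ is its own successor. Proposition~\ref{prop-lower} gives a power lower bound on $\sep_G$, contrary to (1). So (2) holds.

Suppose that a hyperbolic group that is not virtually free splits over elementary subgroups. By \cite[Theorem~1.1]{CM}, its conformal dimension is the maximum of $1$ and the conformal dimensions of the vertex groups. Virtually free groups and virtual surface groups have conformal dimension at most $1$. So (2) implies (3).

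Finally, if $1+\theta>\Confdim\partial G$, then the continuous functions on $G\cup\partial G$ with $E_\theta(u)<\infty$ separate points \cite{BrK}. So (3) implies (1), by Lemma~\ref{lem-energy}.
\end{proof}

\section{Detours}\label{sec-detour}

We prove Lemma~\ref{lem-detour}. As in \cite[Section~6]{LMM}, the group action turns a topological statement into a uniform one.

\begin{proof}[Proof of Lemma~\ref{lem-detour}]
Fix $j$, and suppose that the lemma fails for points $x_i,y_i,z_i\in\Lambda_j$, levels $n_i$ and constants $N_i\to\infty$. Since $H_j$ is quasiconvex, there are $g_i\in H_j$ such that $g_iv(z_i,n_i)$ stays in a finite set. These elements preserve $\Lambda_j$ and $\Lambda_{j-1}$. Pass to a subsequence along which $g_ix_i$, $g_iy_i$ and $g_iz_i$ converge to points $x,y,z\in\Lambda_j$. Put
\[
B_i=\{p\in\Lambda_{j-1}:\rho(p,z_i)<r_{n_i}/N_i\},\qquad O_i=\{p\in\Lambda_{j-1}:\rho(p,z_i)>N_ir_{n_i}\}.
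\]
By \eqref{eq-zoom}, the points $x$ and $y$ differ from $z$, and the sets $g_iB_i$ shrink to $z$.

If $O_i$ is empty for infinitely many $i$, pass to those $i$ and put $w=z$. Since $\Lambda_{j-1}$ has no cut point, $\{z,w\}$ does not separate $x$ from $y$.

Otherwise $n_i\to\infty$. After passing to a subsequence, the rays $g_i\gamma_{z_i}$ converge to a bi-infinite geodesic from a point $w$ to $z$. The geodesics from $v(z_i,n_i)$ to $1$ and to any point of $O_i$ travel together for time at least $\log_aN_i-O(1)$. So the sets $g_iO_i$ shrink to $w$, and \eqref{eq-zoom} shows that $w\ne x,y$. For large $i$, the segment $g_i\gamma_{z_i}([n_i\ell-W,n_i\ell+W])$ lies on the limiting geodesic. As $n_i$ is not straight for $z_i$, the pair $\{z,w\}$ is not the limit set of a line. By Lemma~\ref{lem-pairs}, it does not separate $x$ from $y$ in $\Lambda_{j-1}$.

In both cases, local connectedness gives a path connected open set $U\subset\Lambda_{j-1}$ that contains $x$ and $y$ and whose closure misses $z$ and $w$. For large $i$, the set $U$ contains $g_ix_i$ and $g_iy_i$, and misses $g_iB_i$ and $g_iO_i$. Then $g_i^{-1}U$ contains a path from $x_i$ to $y_i$ that avoids $B_i\cup O_i$. This contradicts the choice of the sequence.
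\end{proof}

\end{document}
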